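# The rate–distortion function of distributed Gaussian source coding is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm approximates the optimal sum rate of the quadratic Gaussian multi-encoder source coding problem, either within a certain constant factor or within any fixed number of bits. The same holds for a fixed number of encoders when the sources are Gaussian vectors or have finite alphabets. Multiterminal source coding therefore has no computable single-letter or finite-letter characterization. The capacity of a memoryless relay network with one source, one destination and a fixed number of relays is also uncomputable. The main new tool is a dimension-free inequality that extracts an orthogonal projection from an arbitrary distributed code. It permits a reduction from MIP\* = RE.

## 1. Introduction

In multiterminal source coding, $k$ encoders observe the components $S_1,\dots,S_k\in\mathbb R^d$ of an i.i.d. source. Encoder $i$ maps its $n$ samples to a message in a finite set $\mathcal M_i$. One decoder receives all messages and must attain
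$$\tfrac1{nd}\,\mathbb E|S_i^n-\hat S_i^n|^2\le D_i\qquad(1\le i\le k).$$
Let $R$ be the infimum of the sum rate $\frac1n\sum_i\ln|\mathcal M_i|$ over all such codes and all $n$.

Shomorony, Avestimehr, Asnani and Weissman [1] proved, for $d=1$, that the Gaussian is the worst source with a given covariance. They describe the characterization of the rate region as one of the central open problems of network information theory.

### Previous results

The Berger–Tung scheme [2] is optimal for two scalar Gaussian encoders (Wagner, Tavildar and Viswanath [3]), for the Gaussian CEO problem [4], and for tree-structured many-help-one problems [5]. For general covariances, Wang, Chen and Wu [6] and Yang, Zhang and Xiong [7] gave sufficient conditions for its sum rate to be optimal. Krithivasan and Pradhan [8] showed that lattice codes can beat it when the decoder wants a linear function of the sources.

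Whether memoryless networks always have computable characterizations is an old question; see Körner [9]. Li [10] proved that exact solvability of network coding is undecidable. Yashfe [11], building on work with Kühne, proved the same for membership in the closed entropic cone. These results concern exact feasibility with unboundedly many variables, and they do not exclude approximation. Approximating capacity is known to be impossible for channels with memory [12]. To our knowledge, no such result was known for memoryless networks.

### New results

**Theorem 1.** There are an integer $k$, constants $0<\rho_0<\rho_1$, and an algorithm with the following property. Given a Turing machine $\mathsf M$ and an integer $d_0$, it outputs $d\ge d_0$ and three instances with rational data:

- **(a)** $kd$ encoders observing jointly Gaussian scalars with positive definite covariance;
- **(b)** $k$ encoders observing jointly Gaussian vectors in $\mathbb R^d$;
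- **(c)** $k$ encoders with finite source and reconstruction alphabets.

In each instance, $R\le\rho_0d$ if $\mathsf M$ halts, and $R\ge\rho_1d$ otherwise.

Case (a) is exactly the problem of [1]. Both bounds survive small changes in the distortion levels, so it does not matter whether the achievable region is replaced by its closure. Fix $c>0$ with $(1+c)^2<\rho_1/\rho_0$.

**Corollary 2.**

1. In each of (a)–(c), no algorithm approximates $R$ within a factor $1+c$, or within any fixed additive constant. In (a), the same holds for the worst-case rate over all sources with the given covariance.
2. No recursively enumerable family of valid lower bounds on $R$ is always tight within a factor $1+c$.
3. In (c), no computable function of the instance bounds the blocklength needed to come within a factor $1+c$ of $R$.
4. The finite-alphabet $k$-encoder region has no single-letter or finite-letter characterization with computable cardinality bounds.

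In item 4, a characterization is a condition, computable from the instance, of this form: there is a joint distribution on specified finite alphabets that satisfies finitely many non-strict rational linear inequalities in its probabilities, its joint entropies, the rates and the distortions. Without cardinality bounds, first-order formulas do exist [13].

*Proof.* An algorithm as in item 1 would decide halting, with $d_0$ large in the additive case. The worst-case statement follows from [1]. A family as in item 2 would enumerate the non-halting machines. A bound as in item 3 would let exhaustive search approximate $R$. For item 4, compactness makes infeasibility of the condition at a given sum rate and distortion vector semidecidable. This would again enumerate the non-halting machines. ∎

In a *primitive relay network*, a source transmits over a memoryless channel to a destination and several relays. Each relay has a noiseless rate-limited link to the destination.

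**Theorem 3.** There is a fixed number of relays for which no algorithm approximates the capacity of primitive relay networks within some absolute factor greater than 1, or within any fixed additive constant. This holds for power-constrained vector Gaussian channels with correlated noise and rational data. It also holds for finite-alphabet channels with an input cost constraint and computable transition probabilities.

### Method and notation

Suppose a signal is masked by the sum of $m$ independent Gaussian vectors, each seen by a different encoder. Removing the mask on a subspace costs each encoder about $\frac12\ln m$ nats per dimension. Section 2 shows that no code does substantially better. Choosing a code thus amounts to choosing subspaces of $\mathbb R^{dn}$. The projections onto these subspaces need not commute, and the blocklength plays the role of the dimension of a quantum strategy. Section 3 constructs an undecidable problem about such projections. Sections 4 and 5 complete the reductions.

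All projections are orthogonal. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Frobenius norm. A matrix acting on one letter acts on $n$ letters as its tensor product with $I_n$, denoted by the same symbol.

Source codes may use shared randomness. Time-sharing between finitely many values of the randomness gives a deterministic code with the same rates and arbitrarily close distortions.

## 2. From codes to projections

**Lemma 4.** Let $L\ge2$ be an integer, $m=2^{L^2}$ and $\kappa\ge1$. Let $X_1,\dots,X_m,Z$ be independent standard Gaussian vectors in $\mathbb R^N$, and let $W_i$ be a finite-valued function of $X_i$. Put
$$J=\operatorname{Cov}\,\mathbb E\big[Z\mid Z+X_1+\dots+X_m,\ W_1,\dots,W_m\big].$$
Then there are a projection $P$ and a matrix $\Delta\succeq0$ such that
$$J\preceq P+\Delta,\qquad \operatorname{tr}P+\kappa\operatorname{tr}\Delta\le\frac{2\sum_iH(W_i)}{m\ln m}+\frac{30\kappa N}{L}.$$

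The number $m$ does not depend on $N$. The proof uses the projection argument behind Stam's inequality and the Hermite expansion familiar from entropic central limit theorems [17]. Averaging over scales to find a subspace is in the spirit of Hochman's inverse theorems [18].

*Proof.* For $T\subseteq[m]$, let $X_T=\sum_{i\in T}X_i$ and $W_T=(W_i)_{i\in T}$. For $t>0$, define
$$\xi_T=\mathbb E[Z\mid X_T+\sqrt tZ,\,W_T],\qquad \Phi_T(t)=\operatorname{Cov}\xi_T=\mathbb E[\xi_TZ^\top].$$
Then $0\preceq\Phi_T(t)\preceq I$ and $J=\Phi_{[m]}(1)$. We repeatedly use the following fact: refining the conditioning increases the covariance of a conditional expectation by exactly the covariance of the change.

**Step 1: entropy.** De Bruijn's identity gives
$$\frac{d}{dt}h(X_i+\sqrt tZ\mid W_i)=\frac{\operatorname{tr}\Phi_{\{i\}}(t)}{2t}.$$
Conditioning on $W_i$ lowers differential entropy by an amount between $0$ and $H(W_i)$. Hence, for $0<t_0<1$,
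$$\int_{t_0}^1\operatorname{tr}\Phi_{\{i\}}(t)\,\frac{dt}t\le2H(W_i)+N\ln2.\tag{1}$$

**Step 2: comparison with $J$.** Let $t\le1$ and $q=\lfloor1/t\rfloor$, and let $T_1,\dots,T_q$ be disjoint. Write $Z=\sqrt t\sum_{i=1}^qZ_i+\sqrt{1-qt}\,Z_0$ with independent standard Gaussians $Z_i$. Reveal $Z_0$, all messages, every $X_{T_i}+\sqrt tZ_i$, and every $X_j$ with $j\notin\bigcup_iT_i$. These determine $Z+X_{[m]}$, so
$$J\preceq t\sum_{i=1}^q\Phi_{T_i}(t)+(1-qt)I.\tag{2}$$

**Step 3: stability.** For disjoint $T,T'$, write $\Phi=\Phi_T(t)$ and $\Phi'=\Phi_{T'}(t)$, and put
$$\phi=\tfrac12\operatorname{tr}(\Phi+\Phi'),\qquad\delta_1=\phi-\operatorname{tr}\Phi_{T\cup T'}(t),\qquad\delta_2=\phi-\operatorname{tr}\Phi_{T\cup T'}(2t).$$
We claim that
$$\phi-\operatorname{tr}(\Phi\Phi')\le2\delta_1+2\delta_2.\tag{3}$$

Conditioning additionally on $(X_i)_{i\notin T}$ does not change $\xi_T$, and it refines the conditioning that defines $\xi_{T\cup T'}$. Thus
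$$\mathbb E|\xi_T-\xi_{T\cup T'}|^2=\operatorname{tr}\Phi-\operatorname{tr}\Phi_{T\cup T'}(t),$$
and likewise for $T'$. It follows that $\mathbb E|\xi_T-\xi_{T'}|^2\le4\delta_1$.

Let $\psi(Z)=\mathbb E[\xi_T\mid Z]$ and $\psi'(Z)=\mathbb E[\xi_{T'}\mid Z]$. For these functions, norms and inner products are taken in Gaussian $L^2$. Since $\xi_T$ and $\xi_{T'}$ are independent given $Z$, the last inequality says that
$$\phi-\langle\psi,\psi'\rangle\le2\delta_1.\tag{4}$$
Let $\psi_j,\psi_j'$ be the Hermite components of degree $j$. Those of degree zero vanish, and $\psi_1(z)=\Phi z$, $\psi'_1(z)=\Phi'z$. Therefore
$$\langle\psi,\psi'\rangle\le\operatorname{tr}(\Phi\Phi')+\nu,\qquad\nu:=\tfrac12\sum_{j\ge2}\big(\|\psi_j\|^2+\|\psi_j'\|^2\big).\tag{5}$$

Now form $\xi_T$ and $\xi_{T'}$ using independent noises $Z_1,Z_2$, and let $\bar Z=(Z_1+Z_2)/\sqrt2$. Then $(\xi_T+\xi_{T'})/\sqrt2$ is the conditional mean of $\bar Z$ given both observations. Its squared $L^2$ distance from
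$$\zeta=\mathbb E[\bar Z\mid X_{T\cup T'}+\sqrt{2t}\,\bar Z,\,W_{T\cup T'}]$$
is $\delta_2$. Condition both variables on $(Z_1,Z_2)$. The first becomes $\chi=(\psi(Z_1)+\psi'(Z_2))/\sqrt2$, and $\zeta$ becomes a function of $\bar Z$. By Jensen's inequality and the identity $\mathbb E[\psi_j(Z_1)\mid\bar Z]=2^{-j/2}\psi_j(\bar Z)$,
$$\begin{aligned}\delta_2&\ge\mathbb E\big|\chi-\mathbb E[\chi\mid\bar Z]\big|^2\\&=\sum_{j\ge1}\Big(\tfrac12\|\psi_j\|^2+\tfrac12\|\psi_j'\|^2-2^{-j-1}\|\psi_j+\psi_j'\|^2\Big)\\&\ge\sum_{j\ge1}\big(\tfrac12-2^{-j}\big)\big(\|\psi_j\|^2+\|\psi_j'\|^2\big)\ \ge\ \nu/2.\end{aligned}$$
Together with (4) and (5), this proves (3).

**Step 4: a random scale.** Put $t_0=2^L/m$ and $\lambda=\ln(1/t_0)=(1-1/L)\ln m$. Independently choose $a$ uniformly from $\{0,\dots,L-1\}$ and $\ln t$ uniformly from $[-\lambda,0]$. Partition $[m]$ uniformly at random into blocks of size $2^a$. There are at least $2/t$ blocks.

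Let $B$ be the average of $\Phi_T(t)$ over the blocks. Averaging (2) over choices of $q$ blocks gives
$$J\preceq B+tI.$$

Let $F(a,t)\in[0,N]$ be the average of $\operatorname{tr}\Phi_T(t)$ over all sets of size $2^a$. By the refinement used in Step 3, it is nonincreasing in $a$. Thus (1) and $\operatorname{tr}B\le N$ give
$$\mathbb E\operatorname{tr}B\le\Big(1-\frac1L\Big)\mathbb EF(0,t)+\frac NL\le\frac{2\sum_iH(W_i)}{m\ln m}+\frac{2N}L.$$

The quantity $\operatorname{tr}B^2$ is at least the average of $\operatorname{tr}(\Phi_T\Phi_{T'})$ over distinct blocks, because $2\operatorname{tr}(\Phi\Phi')\le\operatorname{tr}\Phi^2+\operatorname{tr}\Phi'^2$. So (3) gives
$$\begin{aligned}\mathbb E\operatorname{tr}(B-B^2)&\le4\,\mathbb E[F(a,t)-F(a+1,t)]+2\,\mathbb E[F(a+1,t)-F(a+1,2t)]\\&\le\frac{4N}L+\frac{2N\ln2}\lambda\le\frac{6N}L.\end{aligned}$$
Here the first term telescopes in $a$, and the second shifts the interval of integration by $\ln2$.

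Let $P$ be the spectral projection of $B$ for $[\frac12,1]$, and let $\Delta=|B-P|+tI$. Then $J\preceq P+\Delta$ and $\operatorname{tr}|B-P|\le2\operatorname{tr}(B-B^2)$. Hence
$$\operatorname{tr}P+\kappa\operatorname{tr}\Delta\le\operatorname{tr}B+4\kappa\operatorname{tr}(B-B^2)+\kappa tN.$$
Since $\mathbb Et\le1/\lambda\le2/L$, the stated bound holds in expectation, and so it holds for some realization. ∎

## 3. An undecidable packing problem

A *quantum 3-colouring* of a multigraph $G$ assigns to each vertex $v$ three $n\times n$ projections $Q_{v\alpha}$, for $\alpha\in\{-1,0,1\}$, whose sum is $I$. Its *cost* is the average over edges $uv$ of $\frac1n\sum_\alpha\operatorname{tr}(Q_{u\alpha}Q_{v\alpha})$. Let $\beta(G)$ be the infimum of the cost over all $n$ and all colourings. Real and complex matrices give the same infimum, by identifying $\mathbb C^n$ with $\mathbb R^{2n}$.

We use three known results.

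**Fact A** (Culf and Mastel [15]; see also Harris [16]). There are a constant $\beta_0>0$ and an algorithm mapping each Turing machine to a finite multigraph $G$, such that $\beta(G)=0$ if the machine halts and $\beta(G)\ge\beta_0$ otherwise.

This is the 3-colouring form of MIP\* = RE [14]. We have replaced rational edge weights by multiplicities.

**Fact B** (expanders [19]). There are absolute constants $b_0,c_0$ such that every finite set has permutations $\pi_1,\dots,\pi_{b_0}$ satisfying
$$\sum_s|z_s-\bar z|^2\le c_0\sum_{i,s}|z_s-z_{\pi_i(s)}|^2$$
for every family of vectors $(z_s)$ with mean $\bar z$. They arise by decomposing the adjacency matrix of a regular expander, and they can be found by exhaustive search.

**Fact C** (Kazhdan's property (T) [20]). In every orthogonal representation of $SL_3(\mathbb Z)$, the distance from a vector $z$ to the invariant vectors is at most an absolute constant times $\max_e|ez-z|$. Here $e$ ranges over the six elementary generators.

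From now on, $N=dn$.

**Lemma 5.** There are an integer $g$, a rational $\gamma\in(0,1]$, and an algorithm with the following property. Given $\mathsf M$ and $d_0$, it outputs $d\ge d_0$ and a rational symmetric $gd\times gd$ matrix $C$. The $d\times d$ diagonal blocks of $C$ vanish, $\|C\|\le\frac12$, and:

1. If $\mathsf M$ halts, then for every $\delta>0$ there are $n$ and projections $P^{(1)},\dots,P^{(gd)}$ on $\mathbb R^n$, each of rank $n/3$, such that $P=\bigoplus_uP^{(u)}$ satisfies $\|PCP\|_2^2\le\delta N$.
2. Otherwise, for every $n$ and all projections $P_1,\dots,P_g$ on $\mathbb R^N$, the projection $P=\bigoplus_jP_j$ satisfies
$$\|PCP\|_2^2+|\operatorname{tr}P-gN/3|\ge\gamma N.\tag{6}$$

*Proof.* **Construction.** Take $G$ from Fact A. Let $\Omega$ be its set of half-edges, and let $v(s)$ be the vertex of $s\in\Omega$. Choose a prime $p$ such that $q=p^2+p+1$ exceeds $2|\Omega|$, $d_0$, and an absolute constant specified below. Set $\mathbb R^d=\mathbb R^\Omega\otimes\mathbb R^q$. Let $\iota$ be the matrix on $\mathbb R^d$ that exchanges the two halves of each edge.

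List the following orthogonal *test matrices* as $O_3,\dots,O_b$. Their number is an absolute constant.

- The six elementary generators, acting on $\mathbb R^q$ by permuting the points of the projective plane over $\mathbb F_p$.
- The matrix $\bigoplus_{s\in\Omega}\operatorname{diag}(w_s)$, where $w_s\in\{\pm1\}^q$ and $|w_s-w_{s'}|^2\ge q$ for $s\ne s'$. For the $w_s$, take rows of a Sylvester–Hadamard matrix of order in $(q/2,q]$ and pad them with ones.
- The $b_0$ permutations of $\Omega$ obtained by applying Fact B to each set $\{s:v(s)=v\}$.

Index the blocks of $C$ by pairs $(i,\alpha)$ with $0\le i\le b$ and $\alpha\in\{-1,0,1\}$, so that $g=3(b+1)$. For all $\alpha\ne\alpha'$, the matrix $2gC$ has the following blocks.

| Row | Column | Block |
|---|---|---|
| $(i,\alpha)$ | $(i,\alpha')$ | $I$ |
| $(0,\alpha)$ | $(i,\alpha')$, $i\ge1$ | $I$ |
| $(1,\alpha)$ | $(i,\alpha')$, $i\ge3$ | $O_i$ |
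| $(1,\alpha)$ | $(2,\alpha)$ | $\iota$ |

Complete it symmetrically, with zeros elsewhere. Then $\|C\|\le\frac12$.

**Halting case.** Take a colouring of cost at most $\delta$. After taking the direct sum of its three cyclic colour shifts, every $Q_{v\alpha}$ has rank $n/3$. Put $P_{i\alpha}=\bigoplus_sI_q\otimes Q_{v(s)\alpha}$.

These projections commute with the test matrices. Hence only the blocks containing $\iota$ contribute to $PCP$. Moreover, $\frac1N\sum_\alpha\|P_{1\alpha}\iota P_{2\alpha}\|_2^2$ equals the cost. This proves item 1.

**Non-halting case.** Write the left side of (6) as $\eta^2N$. Let $X\approx Y$ mean $\|X-Y\|_2=O((\eta+q^{-1/2})\sqrt N)$, with an absolute implied constant. All matrices below have bounded operator norm, so we may multiply such relations.

Put $\Sigma_i=\sum_\alpha P_{i\alpha}$. Then
$$\sum_i\|\Sigma_i-I\|_2^2=\frac{gN}3-\operatorname{tr}P+\sum_i\sum_{\alpha\ne\alpha'}\|P_{i\alpha}P_{i\alpha'}\|_2^2.$$
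The first row of the table therefore gives $\Sigma_i\approx I$. The second gives
$$P_{i\alpha}\approx\Sigma_0P_{i\alpha}\approx P_{0\alpha}P_{i\alpha}\approx P_{0\alpha}\Sigma_i\approx P_{0\alpha}=:F_\alpha.$$
The third gives $F_\alpha O_i\approx F_\alpha O_iF_\alpha\approx O_iF_\alpha$. The fourth gives $F_\alpha\iota F_\alpha\approx0$.

Let $H=F_1-F_{-1}$. This symmetric contraction approximately commutes with every test matrix, and
$$H^3\approx H,\qquad F_{\pm1}\approx(H^2\pm H)/2,\qquad F_0\approx I-H^2.\tag{7}$$

Apply Fact C to the conjugation action. It shows that $H\approx\bar H$, where $\bar H$ is the average of $H$ over $SL_3(\mathbb F_p)$. This group is 2-transitive on the projective plane. Hence
$$\bar H=X\otimes(I_q-\Pi)+X'\otimes\Pi,$$
where $\Pi$ projects onto the constants and $X,X'$ are symmetric contractions on $\mathbb R^\Omega\otimes\mathbb R^n$. Since $\Pi$ has rank one, $H\approx X\otimes I_q$.

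The commutator of $X\otimes I_q$ with the sign matrix has squared Frobenius norm
$$\sum_{s\ne s'}|w_s-w_{s'}|^2\|X_{ss'}\|_2^2\ge q\sum_{s\ne s'}\|X_{ss'}\|_2^2.$$
So we may discard the off-diagonal blocks $X_{ss'}$. By Fact B, we may then replace each $X_{ss}$ by its average $H_{v(s)}$ over the half-edges at $v(s)$. Thus
$$H\approx\bigoplus_sI_q\otimes H_{v(s)}.$$

For $x\in[-1,1]$, we have $\operatorname{dist}(x,\{-1,0,1\})\le2|x^3-x|$. By (7), the last relation survives rounding the eigenvalues of each $H_v$ to $\{-1,0,1\}$. Let $Q_{v\alpha}$ be the resulting spectral projections. Again by (7), $F_\alpha\approx\bigoplus_sI_q\otimes Q_{v(s)\alpha}$.

Since $F_\alpha\iota F_\alpha\approx0$, this colouring has cost at most $c_1(\eta^2+1/q)$ for an absolute constant $c_1$. Its cost is also at least $\beta_0$. Requiring $q\ge2c_1/\beta_0$ gives $\eta^2\ge\beta_0/(2c_1)$, which proves item 2. ∎

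## 4. Proof of Theorem 1

### 4.1 The source

Take $C$ from Lemma 5. An $LDL^\top$ factorization and Lagrange's four-square theorem give a rational $gd\times4gd$ matrix $A$ with
$$AA^\top=I+C.$$
Let $A_1,\dots,A_g$ be its blocks of $d$ rows. Then $A_jA_j^\top=I$ and $\|A\|^2\le\frac32$.

Set $\varepsilon=\gamma/(400g)$. For $m=2^{L^2}$, put
$$R_*=\frac16\ln\frac{m+2}\varepsilon+1,\qquad\rho_0=\frac{m\ln m}2\Big(\frac g3+\frac\gamma{24}\Big),\qquad\rho_1=\frac{m\ln m}2\Big(\frac g3+\frac\gamma{12}\Big).$$
Choose $L\ge90/\varepsilon$ so large that $g(m+1)R_*\le\rho_0$. Then choose positive integers $\sigma$ and $r$, in that order, such that
$$\frac{2\rho_1}{\sigma^2}\le\varepsilon,\qquad\frac{2\sigma^2\rho_1}r+2\sigma\sqrt{\frac{8g\rho_1}r}\le\varepsilon.\tag{8}$$
None of these constants depends on $\mathsf M$ or $d$.

Let $\Theta,Z_l'\in\mathbb R^{4gd}$ and $X_{ji},Z_j\in\mathbb R^d$ be independent standard Gaussians, where $j\le g$, $i\le m$ and $l\le r$. A source letter $S$ consists of
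$$X_{ji},\qquad Y_j=A_j\Theta+Z_j+\sum_{i=1}^mX_{ji},\qquad V_l=\Theta+\sigma Z_l'.\tag{9}$$
Its covariance is rational and positive definite. The noisy copies $V_l$ will force the decoder to estimate $\Theta$, while being nearly useless to encode.

In instance (b), each $X_{ji}$ and each $Y_j$ has its own encoder, and each $V_l$ is divided among $4g$ encoders. Thus $k=g(m+1)+4gr$. In instance (a), every scalar coordinate has its own encoder.

Put $\theta_w=1-\frac16\sum_uA_{uw}^2$, so that $\sum_w\theta_w=(4g-g/6)d$. The *baseline* of coordinate $w$ of $V_l$ is $\sigma^2+\theta_w$. The baseline of any other coordinate is its variance. The baseline of a vector encoder is the average of the baselines of its coordinates. In all instances, the distortion levels are the baselines plus $\varepsilon$.

### 4.2 A code when $\mathsf M$ halts

**A quantizer.** Suppose $U\in\mathbb R^\ell$ satisfies $\mathbb E|U|^2\le6v\ell$, and let $0<s^2\le v$. Round each coordinate randomly and without bias to a neighbouring point of $s\mathbb Z$. Given $U$, the errors are independent and centred, with variances at most $s^2/4$.

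Take $b'$ independent repetitions. Send the rounded vector if it lies in the ball of radius $3\sqrt{v\ell b'}$, and send zero otherwise. By the $L^1$ law of large numbers, this truncation causes vanishing mean squared error per coordinate as $b'\to\infty$. Comparing volumes shows that the ball contains at most $(2\pi e\cdot3.5^2v/s^2)^{\ell b'/2}$ grid points. So $\frac12\ln(v/s^2)+3$ nats per coordinate suffice.

**The code.** Take $P=\bigoplus_uP^{(u)}$ from item 1 of Lemma 5. Each index $u$ specifies a block $j$ and a coordinate within it. The scalar encoders of that coordinate of $X_{j1},\dots,X_{jm},Y_j$ project their $n$ samples onto the range of $P^{(u)}$. They then quantize the $\ell=n/3$ coordinates in an orthonormal basis of this range.

For $X_{ji}$, use $v=1$ and $s^2=\varepsilon/m$. For $Y_j$, use $v=m+2$ and $s^2=\varepsilon$. The encoders of $V_l$ send nothing. The sum rate is at most $gd(m+1)R_*\le\rho_0d$.

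By subtraction, and up to the vanishing truncation error, the decoder obtains $P(A\Theta+Z)+e$. Here $Z=(Z_j)_j$, and $e$ is centred given the source, with covariance at most $\frac\varepsilon2P$. The decoder estimates every $V_l$ by
$$\hat\Theta=\tfrac12A^\top\big(P(A\Theta+Z)+e\big)$$
and all other coordinates by zero. Expanding gives
$$\operatorname{Cov}(\Theta-\hat\Theta)\preceq I-\tfrac12A^\top PA+\tfrac14A^\top PCPA+\tfrac\varepsilon4I.$$
The first two terms contribute exactly $\theta_w$ to the distortion of coordinate $w$. The third contributes $O(\sqrt{\delta d})$. For small $\delta$, every distortion is therefore at most its baseline plus $\varepsilon/3$. This proves the upper bound in (a), and hence in (b).

**Robustness.** Suppose another source letter $\tilde S$ can be coupled to $S$ with $\mathbb E|\tilde S-S|^2\le\eta^2$. For small $\eta$, the moment condition of the quantizer still holds. Apart from rounding noise, the estimate is a linear function of the source with norm at most $\sqrt{m+1}$. So, without knowing $n$ or $P$, we can compute $\eta>0$ for which the same scheme attains the baselines plus $\varepsilon/2$ on $\tilde S$.

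### 4.3 A converse when $\mathsf M$ does not halt

We prove that even the vector encoders of (b), with distortions relaxed to the baselines plus $2\varepsilon$, need sum rate at least $\rho_1d$. This also covers (a).

Suppose a code of blocklength $n$ has smaller sum rate. All variables now denote blocks of $n$ letters. Let $W_{ji}$ be the message from $X_{ji}$, and put $W_j=(W_{ji})_i$. Let $W_l'$ collect the messages from $V_l$. Then
$$\sum_{j,i}H(W_{ji})+\sum_lH(W_l')<\rho_1N.\tag{10}$$
Define
$$U_j=Z_j+\sum_iX_{ji},\qquad\xi_j=\mathbb E[Z_j\mid U_j,W_j],\qquad\zeta_l=\mathbb E[Z_l'\mid\Theta,W_l'],$$
and put $J_j=\operatorname{Cov}\xi_j$.

Let $\mathcal G$ be the $\sigma$-field generated by $\Theta$ and all $U_j,W_j,W_l'$. Every message is $\mathcal G$-measurable. By independence, $\mathbb E[Z_j\mid\mathcal G]=\xi_j$ and $\mathbb E[Z_l'\mid\mathcal G]=\zeta_l$. The Gaussian maximum-entropy bound and $-\ln(1-x)\ge x$ give
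$$\mathbb E|\zeta_l|^2\le2I(Z_l';\Theta,W_l')\le2H(W_l').\tag{11}$$
Let $\hat\Theta$ be the conditional mean of $\Theta$ given all messages, and let $\mathcal E=\mathbb E|\Theta-\hat\Theta|^2\le4gN$.

**Step 1: the decoder estimates $\Theta$ well.** By (10) and (11), some $l$ has $\mathbb E|\zeta_l|^2\le2\rho_1N/r$. Orthogonality gives
$$\mathbb E|V_l-\hat V_l|^2=\sigma^2\big(4gN-\mathbb E|\zeta_l|^2\big)+\mathbb E|\Theta-\hat V_l+\sigma\zeta_l|^2.$$
Since $\mathbb E|\Theta-\hat V_l|^2\ge\mathcal E$, the triangle inequality bounds the last term below by $\mathcal E-2\sigma(\mathcal E\,\mathbb E|\zeta_l|^2)^{1/2}$. By (8), the right side is at least $4g\sigma^2N+\mathcal E-\varepsilon N$. The distortion constraints now yield
$$\mathcal E\le\big(4g-g/6+(8g+1)\varepsilon\big)N.\tag{12}$$

**Step 2: a van Trees inequality.** The Gaussian vector
$$T=\Theta-\sum_jA_j^\top Z_j-\sigma^{-1}\sum_lZ_l'$$
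is uncorrelated with every variable in (9). It is therefore independent of the messages, and $\mathbb E[(\Theta-\hat\Theta)T^\top]=I$. In this identity we may replace $T$ by
$$\bar T=\mathbb E[T\mid\mathcal G]=\Theta-\sum_jA_j^\top\xi_j-\sigma^{-1}\sum_l\zeta_l.$$
Given $\Theta$, the variables $\xi_j,\zeta_l$ are independent and centred. The matrix Cauchy–Schwarz inequality therefore gives
$$\mathcal E\ge\operatorname{tr}(\operatorname{Cov}\bar T)^{-1}=\operatorname{tr}\Big(I+\sum_jA_j^\top J_jA_j+J'\Big)^{-1},\tag{13}$$
where $J'=\sigma^{-2}\sum_l\operatorname{Cov}\zeta_l$. By (8), (10) and (11), $\operatorname{tr}J'\le\varepsilon N$.

**Step 3: extracting projections.** Apply Lemma 4 with $\kappa=3$ to each $J_j$. We obtain $P=\bigoplus_jP_j$ and $\Delta=\bigoplus_j\Delta_j$ with $J_j\preceq P_j+\Delta_j$ and
$$\operatorname{tr}P+3\operatorname{tr}\Delta\le\big(g/3+\gamma/12+g\varepsilon\big)N.\tag{14}$$
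For $B,B'\succeq0$, we have $\operatorname{tr}(I+B+B')^{-1}\ge\operatorname{tr}(I+B)^{-1}-\operatorname{tr}B'$. Since $A_jA_j^\top=I$, inequality (13) implies
$$\mathcal E\ge\operatorname{tr}(I+A^\top PA)^{-1}-\operatorname{tr}\Delta-\varepsilon N.$$

The nonzero eigenvalues of $A^\top PA$ are $1+y_i$, where the $y_i\in[-\frac12,\frac12]$ are the eigenvalues of $PCP$ on the range of $P$. The diagonal blocks of $C$ vanish, so $\sum_iy_i=0$. The identity
$$\frac{1+y}{2+y}=\frac12+\frac y4-\frac{y^2}{4(2+y)}$$
now gives
$$\mathcal E\ge4gN-\tfrac12\operatorname{tr}P+\tfrac1{10}\|PCP\|_2^2-\operatorname{tr}\Delta-\varepsilon N.\tag{15}$$

Put $x=\operatorname{tr}P-gN/3$ and $z=\operatorname{tr}\Delta+10g\varepsilon N$. By (12) and (15), $\|PCP\|_2^2\le5(x+2z)$. In particular $x+2z\ge0$, so $|x|\le x+4z$. Then (6) and (14) give
$$\gamma N\le6x+14z\le6(x+3z)\le\big(\gamma/2+186g\varepsilon\big)N<\gamma N.$$
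This contradiction proves the lower bound in (a) and (b).

### 4.4 Finite alphabets

Let $\eta>0$ be small. Choose a finite, equally spaced rational grid $\mathcal X$ with spacing at most $\eta$. Make it fine and wide enough that coordinatewise rounding $Q$ satisfies $\mathbb E|Q(S)-S|^2\le\eta^2/4$.

The law $\mu$ of $Q(S)$ has positive, computable probabilities. For any rational $\eta'\in(0,1)$, we can therefore compute a rational probability distribution $\tilde\mu\ge(1-\eta')\mu$. Write $\tilde\mu=(1-\eta')\mu+\eta'\mu'$.

Let $\tilde S$ equal $Q(S)$ with probability $1-\eta'$, and an independent sample from $\mu'$ otherwise. Then $\tilde S$ has law $\tilde\mu$. For small enough $\eta'$, we have $\mathbb E|\tilde S-S|^2\le\eta^2$. Instance (c) has source law $\tilde\mu$, source and reconstruction alphabets $\mathcal X^d$, and the distortion levels of (b).

If $\mathsf M$ halts, use the robust code of Section 4.2 and round its estimates to the grid. This increases each root mean squared error by at most $\eta$.

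Conversely, the Gaussian encoders of (b) can simulate $\tilde S$ exactly using shared randomness. A code for (c) thus gives a code for (b) with the same rates, and with root mean squared errors larger by at most $\eta$.

For a computably small $\eta$, the first code meets the distortion levels of (c), and the second falls under Section 4.3. Both statements hold with slack. This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 3

Keep $A$, $\varepsilon$ and the formula for $R_*$, and set $\kappa=4/\varepsilon$. Now $\Theta$ is the channel input, with average power at most $7gd/3$. The destination receives $Y=(Y_j)_j$ from (9). Relay $(j,i)$ observes $X_{ji}$ and has a link of rate $d\lceil R_*\rceil$. There are $gm$ relays, where we choose the absolute constant $L$ so large that
$$\frac{2g\lceil R_*\rceil}{\ln m}+\frac{30g\kappa}L\le\frac g3+\varepsilon.\tag{16}$$
Write $\mathrm{Cap}$ for the capacity.

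**Halting case.** Take $P$ from item 1 of Lemma 5. Use the input $\Theta=A^\top V$ with $V\sim\mathcal N(0,7P)$. Its expected energy is $7gN/3$. The relays quantize as in Section 4.2, and the destination obtains $V+PCPV+PZ+e$.

Multiplying by $7/8$ estimates $V$ with mean squared error at most $7/8+\varepsilon/2$ per dimension, when $\delta$ is small. The Gaussian maximum-entropy bound and the channel coding theorem for blocks give
$$\frac{2\,\mathrm{Cap}}d\ge\frac g3\ln\frac7{7/8+\varepsilon}\ge\frac g3\ln8-g\varepsilon.\tag{17}$$

**Non-halting case.** Consider any code, and let $W$ collect the relay messages. By Fano's inequality, it suffices to bound $I(\Theta;Y\mid W)$. Define $U=(U_j)_j$ and $J_j$ as in Section 4.3. Lemma 4 and (16) give block-diagonal $P,\Delta$ with
$$\bigoplus_jJ_j\preceq P+\Delta,\qquad x+\kappa\operatorname{tr}\Delta\le\varepsilon N,\qquad x:=\operatorname{tr}P-gN/3.\tag{18}$$

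The score of $U_j$ given $W_j$ is $-\xi_j$, so $\bigoplus_jJ_j$ is the Fisher information matrix of $U$ given $W$. Let $Z''$ be an independent Gaussian with covariance $\kappa(I-P)$. Adding independent noise decreases the Fisher information matrix. De Bruijn's identity therefore gives
$$h(U+Z''\mid W)-h(U\mid W)\le\frac\kappa2\operatorname{tr}\Big((I-P)\bigoplus_jJ_j\Big)\le\frac\kappa2\operatorname{tr}\Delta.$$
Also $h(Y\mid W)\le h(Y+Z''\mid W)$. Revealing all $X_{ji}$, and then separating the range and kernel of $P$, gives
$$\begin{aligned}2I(\Theta;Y\mid W)&\le2I(\Theta;A\Theta+Z+Z'')+\kappa\operatorname{tr}\Delta\\&\le2I(\Theta;PA\Theta+PZ)+\kappa^{-1}\mathbb E|A\Theta|^2+\kappa\operatorname{tr}\Delta.\end{aligned}$$

The middle term is at most $g\varepsilon N$. The first is at most $\sum_i\ln(1+p_i\lambda_i)$, where $\lambda_i=1+y_i$ as before and the powers $p_i\ge0$ sum to at most $7gN/3$. Concavity of the logarithm gives
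$$\ln(1+p\lambda)\le\frac p8+f(\lambda),\qquad f(\lambda):=\ln(8\lambda)+\frac1{8\lambda}-1.$$
On $[\frac12,\frac32]$ we have $f''\le-\frac29$. Using $\sum_iy_i=0$ and then (6),
$$\begin{aligned}\sum_i\ln(1+p_i\lambda_i)&\le\frac{gN}3\ln8+f(1)x-\frac19\|PCP\|_2^2\\&\le\frac{gN}3\ln8-\frac{\gamma N}9+f(1)x+\frac{|x|}9.\end{aligned}$$
Since $f(1)=\ln8-\frac78$, both numbers $f(1)\pm\frac19$ lie in $[1,2]$. Treating the two signs of $x$ separately, (18) gives $f(1)x+|x|/9+\kappa\operatorname{tr}\Delta\le2\varepsilon N$. Hence
$$\frac{2\,\mathrm{Cap}}d\le\frac g3\ln8-\frac\gamma9+3g\varepsilon.\tag{19}$$
As $g\varepsilon=\gamma/400$, the bounds (17) and (19) are separated by a positive absolute constant. Since $d$ can be made arbitrarily large, either kind of approximation would decide halting.

**Finite alphabets.** Restrict the input to a finite symmetric grid containing zero, and round all channel outputs to that grid. This cannot increase capacity, so (19) still holds.

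In the halting case, round the input towards zero, which does not increase its power. Every scalar input and output in the unrounded scheme is Gaussian, with variance bounded independently of $n$ and $P$. We can therefore compute a grid for which the estimation error stays below $7/8+\varepsilon$. Then (17) also holds. ∎

## 6. Scope

The fixed numbers of encoders and relays produced by the proof are enormous. In the scalar Gaussian case, the number of encoders grows with the instance. The results do not settle computability for two finite-alphabet encoders, or for any fixed number of scalar Gaussian encoders. They also do not exclude approximation within a sufficiently large constant number of bits *per scalar encoder*.
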